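# Edit Distance to Dyck Language within a Factor $1+o(1)$ in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

How quickly can a string of $n$ parentheses be made well-balanced with nearly the fewest insertions, deletions and substitutions? Saha gave a near-linear time reduction to string edit distance that loses a logarithmic factor, and asked whether the loss can be avoided. The fastest known constant-factor approximation takes $\tilde O(n^{1.971})$ time, and the fastest known $(1+\epsilon)$-approximation takes $\tilde O(n^2/\epsilon)$ time.

We give a randomized algorithm with approximation factor $1+o(1)$ and running time $n^{1+o(1)}$. It works for any number of parenthesis types and any distance, and it outputs the repaired string.

## 1 Introduction

The language $\mathrm{Dyck}(s)$ consists of the well-balanced strings over $s$ types of parentheses. For a string $y$, let $D(y)$ be the least number of insertions, deletions and substitutions that take $y$ into this language. Computing $D$ is the basic case of error-correcting parsing [2], and it models the repair of nested documents such as XML. Dynamic programming solves it in cubic time.

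Saha [17] showed that a $\beta$-approximation for string edit distance gives an $O(\frac1\epsilon\beta\log D(y))$-approximation for $D(y)$, with $\tilde O(n^{1+\epsilon})$ additional time. We remove both the logarithm and the factor $\beta$.

**Theorem 1.** *There is a randomized algorithm that, given a string $y$ of $n$ parentheses of any number of types, runs in time*
$$n^{1+O(\log\log\log n/\log\log n)}$$
*and, with probability at least $1-1/n$, makes $y$ well-balanced using at most $\left(1+\frac1{\log\log n}\right)D(y)$ edits.*

In particular, for every fixed $\epsilon>0$ there is a $(1+\epsilon)$-approximation in time $n^{1+o(1)}$. Both the factor and the exponent in Theorem 1 are optimal up to $o(1)$ terms.

### 1.1 Related Work

Write $d=D(y)$. It can be computed exactly in $\tilde O(n^{2.687})$ time [7], or in $O(n+\mathrm{poly}(d))$ time [5, 10, 11]. An exact almost-linear algorithm is unlikely [1].

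Koucký and Saks [12] made Saha's reduction deterministic, and a dynamic reduction appears in [8]. With the string algorithm of Andoni and Nosatzki [4], the static reductions give a factor $O_\epsilon(\log d)$ in time $n^{1+\epsilon}$. Das, Kociumaka and Saha [9] obtained a constant factor in $\tilde O(n^{1.971})$ time, $3+\epsilon$ in $\tilde O(nd/\epsilon)$ time, and $1+\epsilon$ in $\tilde O(n^2/\epsilon)$ time. To our knowledge these are the best previous bounds.

For string edit distance, Mao and Rubinstein [13] gave a slightly subquadratic approximation scheme. A recent preprint of OpenAI [15] gives a $(1+\epsilon)$-estimate in expected time $n^{1+o(1)}$ for fixed $\epsilon$. Inserting it into the known reductions leaves the logarithmic loss. Even for opening parentheses followed by closing ones, the direct translation to string edit distance loses a factor of two, since one substitution repairs "((".

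We use no theorem of [15], but Section 2 follows its plan. Rounds of refinement, bands, online prediction with shared samples, clipping at the true cost, and the way dependencies are counted all appear there. That alignments are nearly straight at most scales is the insight of [13].

Our prediction rule is that of Steinhardt and Liang [19], in the framework of [16]. Section 3 boosts an approximation in small steps, as Saks and Seshadhri [18] do, and uses monotonicity along diagonals [20]. Decompositions into non-crossing pairs of windows come from [9]. We pass from estimates to edits in the manner of [6].

### 1.2 Techniques & Roadmap

A *matching* of $y$ is a non-crossing set of disjoint pairs of letters, in which no pair is a closing letter followed by an opening one. A pair $a\bar a$ costs 0. Every other pair, and every unmatched letter, costs 1. It is standard that $D(y)$ is the least cost of a matching, and that a matching gives a repair of the same cost [9, 11].

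A letter is *faulty* if it is in no pair of cost 0. An optimal matching has at most $2D(y)$ faulty letters. The *height* of a string is its number of opening letters minus its number of closing letters. The next lemma is proved in the appendix.

**Lemma 2.**

1. *Cancelling an adjacent pair $a\bar a$ does not change $D$.*
2. *$|D(uzv)-D(uv)|\le D(z)$.*
3. *$D(y)\le |y|/2+1$.*
4. *Every prefix of $y$ has height at least $-2D(y)$, and every suffix has height at most $2D(y)$.*

We use two known algorithms.

* **[3]** For $2\le c\le m$, the edit distance of strings of length at most $m$ can be approximated within a factor $O(c\log_c m)$, with high probability, in time $mc(\log m)^{O(\log_c m)}$.
* **[5, 11]** Given $d$, one can compute $\min\{D(y),d+1\}$ in time $O(|y|+d^{16})$.

Throughout, $n$ is the length of the original input and exceeds a suitable constant. We use a RAM with $O(\log n)$-bit words, and set
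$$\lambda=\lceil\log\log n\rceil,\qquad \zeta=(\log\lambda)/\lambda,\qquad \sigma=\lambda^{-6}.$$
Other parameters are local to their sections.

An *$\alpha$-estimate* of $x$ is a number in $[x,\alpha x]$. We replace each randomized estimator by the median of $O(\log n)$ runs, aborting runs that exceed their time bound. Our recursions have depth $\lambda^{O(1)}$, so this costs a factor $n^{o(\zeta)}$. By a union bound, we may assume that all estimates used to define an instance are correct, including those never evaluated.

#### Sampling a Shortest Path (Section 2)

We first consider a graph whose edges have known costs and small hidden discounts. Under a geometric condition, its shortest path can be estimated after reading only $R^{o(1)}$ of its $R$ layers. The graph need not come from an alignment, and edges may skip many layers. We apply this result twice.

#### Strings with One Peak (Section 3)

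A *one-peak* string consists of opening letters followed by closing letters. If recombining rough estimates fails to improve them, then an optimal alignment is almost a shortest path for those estimates. Their distance function then supplies the layers for Section 2.

**Theorem 3.** *For a one-peak string $y$ of length $m\le n$, a $(1+O(\sigma))$-estimate of $D(y)$ can be computed with high probability in time $mn^{O(\zeta)}$.*

#### The Main Algorithm (Section 4)

Cut a general string into blocks. We show that a nearly optimal matching never joins a letter deep inside a local peak to another block. After those deep parts are sealed off, pairs of blocks differ from one-peak strings by material of weight $O(D(y)/\sigma)$. Theorem 3 now supplies the known costs, and the effect of that material is the hidden discount.

**Theorem 4.** *For any string $y$ of length $m\le n$, a $(1+O(\lambda^{-4}))$-estimate of $D(y)$ can be computed with high probability in time $mn^{O(\zeta)}$.*

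## 2 Analysis of Shortest-Path Sampling

Let $\Gamma$ be a directed graph in which each vertex has an integer *level* $\tau$ and a real *offset* $p$. It has a source of level 0 and a sink of level $R$. Write $\Delta\tau$ and $\Delta p$ for the changes along an edge.

Each edge has a known cost $U$ and a hidden *gain* $g$, where
$$U\ge\max\{\Delta\tau,|\Delta p|\},\qquad 0\le g\le\max\{\Delta\tau,0\}.$$
Its true cost is $w=U-g$. *Reading layer $\ell$* reveals the gains of all edges $(a,a')$ with $\tau(a)\le\ell<\tau(a')$. Paths may repeat vertices.

Subdivide each edge with $\Delta\tau\ge2$ into $\Delta\tau$ equal edges, dividing $U$, $g$ and $\Delta p$ equally. Vertices of the subdivided graph are called *points*, and $\mathrm{dist}$ denotes $U$-distance in that graph.

**Definition.** A path of $\Gamma$ from $a$ to $a'$ *straddles* $(\ell,q)$ if
$$\ell-\tau(a)\ge|q-p(a)|+2\quad\text{and}\quad\tau(a')-\ell\ge|q-p(a')|+2.$$
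The graph has the *switching property* if, whenever $Q,Q'$ straddle the same $(\ell,q)$, all points $x\in Q$ and $x'\in Q'$ of level $\ell$ satisfy $\mathrm{dist}(x,x')\le\lambda^{20}(U(Q)+U(Q'))$.

**Theorem 5.** *Let $\kappa=\lambda^{-20}$ and $n^\kappa\le R\le n$. Suppose that $\Gamma$ has the switching property and that its subdivision has size $R^{O(1)}$. In time $R^{O(1)}$, reading $R^{O(\zeta)}$ layers, one can compute a number $W$ with the following guarantee. Fix $\gamma,\gamma'\in[0,2]$ and a source–sink path $P$ whose edges satisfy*
$$g\le\gamma(U-\Delta\tau)+\gamma'(\Delta\tau-|\Delta p|).\tag{1}$$
*Then, with high probability,*
$$\min_Q w(Q)\le W\le w(P)+2\gamma(U(P)-R)+O(\kappa U(P)),$$
*where the minimum is over source–sink paths.*

### 2.1 The Algorithm

Set
$$M=\lceil(\log n)^{1/100}\rceil,\quad J=\lfloor\log_MR\rfloor-1,\quad T=\lceil J/\lambda\rceil,\quad S=\lambda^{22},\quad \epsilon=S^{-3},\quad s=\lambda^2/\epsilon^2.$$
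Then $M^{90}\le J\le M^{100}$, and every fixed power of $\lambda$ is $M^{o(1)}$.

Choose a uniform residue modulo $M^J$. The *roots* are the intervals $[\ell,\ell+M^J]\subseteq[0,R]$ with $\ell$ in that residue class. There are at most $M^2$ roots, and they cover all but $2R/M$ layers. Split each root recursively into $M$ equal parts, down to length 1.

A node $I=[\ell,\ell+L]$ has children $I_1,\dots,I_M$ and boundaries $\ell_i=\ell+iL/M$. Each internal node draws, once and independently, a sample of $s$ uniform children with replacement.

For $0\le t\le T$ we define a table $V_{I,t}(x,x')$, indexed by points of levels $\ell$ and $\ell+L$. Initially $V_{I,0}=\mathrm{dist}$. In round $t\ge1$, node $I$ receives *offers*, each a value for some pair $(z,z')$ of such points:

* **(a)** For each edge of $\Gamma$ spanning $I$, the $w$-cost of its segment over $I$.
* **(b)** If $I$ is internal, every entry of the min-plus product of $V_{I_1,t-1},\dots,V_{I_M,t-1}$.
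* **(c)** If $L\ge M^{310}$, one value from each band, as defined below.

The entry $V_{I,t}(x,x')$ is the minimum of $V_{I,t-1}(x,x')$ and of $\mathrm{dist}(x,z)+\text{value}+\mathrm{dist}(z',x')$ over all offers. Every offer will be at least $\mathrm{dist}(z,z')-L$. Hence
$$\begin{gathered}\mathrm{dist}-L\le V_{I,t}\le V_{I,t-1}\le\mathrm{dist},\\ V_{I,t}(x,x')\le\mathrm{dist}(x,z)+V_{I,t}(z,z')+\mathrm{dist}(z',x').\end{gathered}\tag{2}$$

**Bands.** Put $r_1=L/M^{300}$ and $r_2=L/M^{10}$. Let $C(\ell,q,r)$ be the set of level-$\ell$ points on paths that straddle $(\ell,q)$ and have $U$-cost at most $3M^4r$. By switching, this set has diameter $O(\lambda^{20}M^4r)$.

A *line* is an arithmetic progression $q_0,\dots,q_M$ whose ends are multiples of $L/M^{12}$ and differ by at most $L$. It determines sets $Z_0,\dots,Z_M$ as follows. For each multiple $q$ of $r_1/M$ with $|q-q_i|\le L$, put into $Z_i$ one fixed point of
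$$C(\ell_i,q_i,r_2)\cap C(\ell_i,q,r_1),$$
if there is one.

A *band* is a line together with a choice of $z_0\in Z_0$ and $z_M\in Z_M$. Its *routes* are the sequences $z=(z_0,\dots,z_M)$ with $z_i\in Z_i$. There are $M^{O(M)}$ routes. Define
$$f_t(z)=\sum_iV_{I_i,t}(z_{i-1},z_i),\qquad G_t(z)=\big((V_{I_i,t-1}-V_{I_i,t})(z_{i-1},z_i)\big)_{i=1}^M.$$
Discard bands that have no route with finite $f_0$. In the remaining bands all routes are finite.

For a nonnegative vector $G$, let $\mathrm{Tr}\,G$ be its sum with the $\lceil\epsilon M\rceil$ largest entries omitted. This function is concave and 1-Lipschitz for the $\ell_1$ norm. Fix a route $z^\circ$, put $\eta=M^2/L$, and let
$$d_t(z)=\mathrm{Tr}\,G_t(z^\circ)-\mathrm{Tr}\,G_t(z),\qquad c_t=f_{t-1}+d_t,\qquad Y_t=\exp\Big(-\sum_{1\le t'<t}(\eta c_{t'}+\eta^2d_{t'}^2)\Big).$$
Let $\mathbb E_t$ denote expectation over a route drawn with probability proportional to $Y_te^{-\eta f_{t-1}}$. This distribution depends only on rounds before $t$.

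Let $\phi(x)$ be the fraction of entries of $\mathbb E_tG_t$ that exceed $x$, and let $\hat\phi(x)$ be that fraction in the sample. The band offers, for $(z_0,z_M)$, the value
$$o_t=\max\Big\{\mathbb E_tf_{t-1}-M\int_0^\infty(\hat\phi(x)-\epsilon/2)^+dx,\ \ \mathrm{dist}(z_0,z_M)-L\Big\}.$$

**Output.** Let $V$ be the min-plus product of $\mathrm{dist}(\text{source},\cdot)$, the round-$T$ tables of the roots, and $\mathrm{dist}(\cdot,\text{sink})$. Return $W=V+2\kappa(V+R)$.

Arithmetic to precision $n^{-O(1)}$ suffices. The analysis applies to the tables actually stored, and rounding changes each inequality negligibly.

**Lemma 6.** *The algorithm reads $R^{O(\zeta)}$ layers and takes $R^{O(1)}$ time.*

*Proof.* Compute only the tables that are needed. Round $t\ge1$ at $I$ needs one fixed layer of $I$, the earlier rounds at $I$ and its children, and round $t$ at its sampled children.

So a node reads a layer only if fewer than $T$ of the steps from its root go to unsampled children. There are at most $M^2(J+1)(2s)^JM^T=R^{O(\zeta)}$ such nodes, since $\log M=\Theta(\lambda)$. The sets $C$ are found by shortest-path computations. Routes can be enumerated because $M^{O(M)}=R^{o(1)}$. ∎

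A *site* $(I,k)$ consists of the bands of $I$ with $p(z_0)\in[kL,(k+1)L)$. It is *good* if $|\hat\phi-\phi|\le\epsilon/2$ everywhere, for all its bands and all rounds. Otherwise it is *bad*.

**Lemma 7.** *Conditioned on the residue and on the samples of shorter nodes, each site is bad with probability at most $(\log n)^{-10}$. These events are independent for sites at distinct nodes of equal length. For a band in a good site, $o_t\ge\min_zf_t(z)$, and for every route $z$ and every $T'\le T$,*
$$\sum_{t=1}^{T'}o_t\le\sum_{t=1}^{T'}\big(f_{t-1}(z)-\mathrm{Tr}\,G_t(z)\big)+O(\lambda L/M).$$

*Proof.* Since $|p(z_0)-q_0|\le6M^4r_2\le L$, a site has $M^{O(1)}$ bands. The conditioning fixes all their functions $\phi$. By the Dvoretzky–Kiefer–Wolfowitz inequality [14], a given band fails in a given round with probability at most $2e^{-s\epsilon^2/2}=2e^{-\lambda^2/2}$. A union bound gives the probability claim. Independence holds because different nodes use different samples.

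In a good site, the term subtracted from $\mathbb E_tf_{t-1}$ lies between $\mathrm{Tr}(\mathbb E_tG_t)$ and the sum of the entries of $\mathbb E_tG_t$. By concavity and (2),
$$\mathbb E_tf_t\le o_t\le\mathbb E_t[f_{t-1}-\mathrm{Tr}\,G_t].$$
The diameter bound and (2) give $|d_t|=O(\lambda^{20}M^5r_2)\le L/M^4$. Also $\sum_t|d_t(z)|\le2L$. Using $e^{x-x^2}\le1+x$ for $|x|\le1/2$, and Jensen's inequality,
$$\frac{\sum_zY_{t+1}(z)}{\sum_zY_t(z)}=\frac{\mathbb E_te^{-\eta d_t-\eta^2d_t^2}}{\mathbb E_te^{\eta f_{t-1}}}\le e^{-\eta\mathbb E_tc_t}.$$
Multiplying over $t\le T'$ and keeping one term of the final sum gives
$$\sum_t\big(\mathbb E_tc_t-c_t(z)\big)\le\frac{O(M\log M)}\eta+\eta\sum_td_t(z)^2=O(\lambda L/M).$$
Finally, $c_t$ differs from $f_{t-1}-\mathrm{Tr}\,G_t$ by a quantity independent of the route. ∎

### 2.2 The Lower Bound

**Lemma 8.** *With probability $1-o(1)$, some source–sink path $Q$ has $w(Q)\le W$.*

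*Proof.* We associate with each finite entry $V_{I,t}(x,x')$ a path $Q$ from $x$ to $x'$ and a set of bad sites, at most one per node in the subtree of $I$. They will satisfy
$$\max\{w(Q),U(Q)-L\}\le V_{I,t}(x,x')+\text{(total length of those nodes)}.$$
For each node length, $Q$ will also visit the offset ranges of those sites in the left-to-right order of their nodes.

The construction is by induction. Round 0 and offers (a) are immediate. For (b), and for a band in a good site, concatenate the children's paths, using Lemma 7 in the latter case. For a band in a bad site, take a shortest $U$-path from $z_0$ to $z_M$ and record the site. Shortest $U$-paths supply the connections at the two ends. In the same way we get a source–sink path $Q$ for $V$.

Suppose that $f$ recorded sites have node length $L$. Represent each by its node's index and its integer $k$. Starting from $(0,\lfloor p(\text{source})/L\rfloor)$, they form a chain with increasing first coordinates. Its $\ell_1$-length is at most $(R+U(Q))/L+f$.

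Put $\beta=\kappa/(4J)$. The number of chains of $f$ sites with length at most $f/\beta$ is at most
$$2^f\binom{\lfloor f/\beta\rfloor+2f}{2f}\le(4/\beta^2)^f.$$
Each consists entirely of bad sites with probability at most $(\log n)^{-10f}$. So with probability $1-o(1)$ no such chain is entirely bad, for any $f\ge1$ and any $L$.

In that event $fL\le2\beta(R+U(Q))\le4\beta U(Q)$. The recorded nodes therefore have total length at most $\kappa U(Q)$. This gives first $U(Q)\le2(V+R)$, and then $w(Q)\le W$. ∎

### 2.3 The Upper Bound

Let $x_k$ be the first point of level $k$ on $P$. Call the $R$ subdivided edges entering $x_1,\dots,x_R$ *first edges*. Each remaining stretch of $P$ begins and ends at the same level. By (1), these stretches have total gain at most $\gamma(U(P)-R)$.

Since $V\le U(P)$, the upper bound is immediate if $U(P)>MR$. Assume from now on that $U(P)\le MR$.

For $I=[\ell,\ell+L]$, let $P_I$ be the part of $P$ from $x_\ell$ to $x_{\ell+L}$. The *slope* of $I$ is $(p(x_{\ell+L})-p(x_\ell))/L$. A level is *light* if every interval $I\subseteq[0,R]$ having it as an endpoint satisfies $U(P_I)\le M^4|I|$.

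Consider an interval of length $L=M^j$, where $310\le j\le J$. Its *probes* are the levels $\ell_i$, $\ell_i\pm r_1$ and $\ell_i\pm r_2$. It is *regular* if:

1. Every probe lies in $[1,R]$ and is light.
2. For every probe $k$, the edge of $\Gamma$ through which $P$ enters $x_k$ has $\Delta\tau\le r_1/M^6$.
3. Its slope is within $M^{-12}$ of the slopes of its children and of all intervals $[\ell_i-r,\ell_i]$ and $[\ell_i,\ell_i+r]$, for $r\in\{r_1,r_2\}$.

**Lemma 9.** *Among all intervals $I\subseteq[0,R]$ of lengths $M,\dots,M^J$, all but $O(JR/M^2)$ are regular or have $P_I$ inside one edge of $\Gamma$.*

*Proof.* Only $O(R)$ intervals have $j<310$ or a probe outside $[1,R]$.

Cover the non-light levels by intervals witnessing this, with overlap at most two. This shows that there are $O(U(P)/M^4)=O(R/M^3)$ such levels. Each is a probe of $O(MJ)$ intervals, so condition 1 fails $O(JR/M^2)$ times.

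For condition 2, fix an edge $e$ of $P$. The levels first reached through $e$ form a range of size at most $\Delta\tau(e)$. If $I$ has a probe in this range and $P_I$ is not inside $e$, then $I$ is within $O(M^j)$ of an end of the range. So there are $O(\min\{M^j,M\Delta\tau(e)\})$ such intervals of length $M^j$. A violation requires $M^j<M^{306}\Delta\tau(e)$. Summing over $j$ and $e$ gives $O(MU(P))=O(M^2R)$ violations.

For condition 3, interpolate $p(x_k)$ linearly between light levels and extend it by constants outside them. The sequence of increments has squared $\ell_2$ norm at most $M^8R$.

Fix one of the $O(M)$ slope comparisons. Where condition 1 holds, the slope difference is a convolution of this sequence, evaluated at $\ell$. The kernel is the difference of two uniform distributions on intervals of length at least $M^{j-300}$ inside $[-M^j,2M^j]$. Its Fourier transform at $\theta\in[-\pi,\pi]$ is therefore
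$$O\big(\min\{1,\ |\theta|M^j,\ M^{300}/(|\theta|M^j)\}\big).$$
The squares of these bounds sum over $j$ to $O(1)$. By Parseval's identity, the squared slope differences sum over $j$ and $\ell$ to $O(M^8R)$. Hence condition 3 fails $O(M\cdot M^{24}\cdot M^8R)$ times. The lemma follows from $J\ge M^{90}$. ∎

Let $\hat w(I)$ be $U(P_I)$ minus the gains of the first edges in $P_I$. Define
$$v_I(t)=\big(V_{I,t}(x_\ell,x_{\ell+L})-\hat w(I)\big)^+,\qquad \bar v_I=\sum_iv_{I_i},\qquad\|v\|=\sum_{t=0}^T|v(t)|.$$
The function $v_I$ is nonincreasing, with values in $[0,L]$. We have $v_I(0)\le\bar v_I(0)$, and offers (b) give $v_I(t)\le\bar v_I(t-1)$. Consequently
$$\sum_{t=0}^T(v_I(t)-\bar v_I(t))^+\le L.\tag{3}$$

Descend from the roots. Stop at $I$ if it is a leaf, if $P_I$ lies in one edge, or if $I$ is *steep*, meaning that its slope exceeds $1-1/M$ in absolute value. Call the other nodes reached *expanded*.

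For an expanded node, let $\mathrm{Top}_I(t)$ be the sum of the $\lceil\epsilon M\rceil$ largest of the drops $v_{I_i}(t-1)-v_{I_i}(t)$.

**Lemma 10.** *With probability $1-o(1)$, all expanded nodes, except some of total length at most $JR/M$, satisfy*
$$\|v_I\|\le\|\bar v_I\|+\sum_{t=1}^T\mathrm{Top}_I(t)+O(\lambda L/M).$$

*Proof.* Let $I$ be expanded and regular, and let $r\in\{r_1,r_2\}$. Extend the part of $P$ from $x_{\ell_i-r}$ to $x_{\ell_i+r}$ outward to vertices of $\Gamma$. By conditions 1 and 2, each extension costs at most $r_1/M^2$, so the resulting path costs at most $3M^4r$.

This path straddles $(\ell_i,q)$ whenever $|q-p(x_{\ell_i})|\le r/(2M)$. Indeed, on each side the level gap is at least $r$, and the offset gap is at most
$$r(1-1/M+M^{-12})+r_1/M^2+r/(2M)\le r-2.$$

Choose the line whose ends are nearest to $p(x_{\ell_0})$ and $p(x_{\ell_M})$. By condition 3, $|q_i-p(x_{\ell_i})|\le2L/M^{12}\le r_2/(2M)$. So $x_{\ell_i}$ lies in one of the intersections defining $Z_i$. Its representative $z_i$ is within distance $O(\lambda^{20}M^4r_1)$ of $x_{\ell_i}$, in both directions. We have found a band and a route $z$ that do not depend on the samples.

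The quantity $f_{t-1}(z)-\mathrm{Tr}\,G_t(z)$ is a sum of round-$(t-1)$ entries for $\lceil\epsilon M\rceil$ children and round-$t$ entries for the others. By (2), it is at most
$$\hat w(I)+\bar v_I(t)+\mathrm{Top}_I(t)+L/M^{200}.$$
Similarly, $V_{I,t}(x_\ell,x_{\ell+L})\le o_t+L/M^{200}$. If the site is good, apply Lemma 7 with $T'$ the last round in which $v_I$ is positive. This gives the inequality. If there is no such round, it is trivial.

An interval of length $L$ is a node with probability at most $1/L$. By Lemmas 7 and 9, the exceptional nodes have expected total length $O(JR/M^2)$. Markov's inequality completes the proof. ∎

The terms $\mathrm{Top}_I$ are large when different children improve in different rounds. In that case their sum improves more gradually than they do. An entropy argument limits how often this can happen.

**Lemma 11.** *Summed over expanded nodes, $\sum_I\sum_t\mathrm{Top}_I(t)=O(\lambda JR/S)$.*

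*Proof.* Extend a nonincreasing function $v:\{0,\dots,T\}\to[0,L]$ by $L$ on the left and 0 on the right. Put
$$A(t)=v(t-S)-v(t)+L/T,\qquad H(v)=\frac1S\sum_{t=0}^{T+S}A(t)\ln\frac{A(t)}L.$$
Here $1/T\le A/L\le2$ and $\sum_tA(t)\le2SL$. Each value $v(t)$, for $0\le t\le T$, occurs in two terms. Hence
$$|H(v)|=O(\lambda L),\qquad|H(v)-H(v')|=O(\lambda/S)\,\|v-v'\|.\tag{4}$$

At an expanded node, let $A_i$ belong to $v_{I_i}$, with length $L/M$, and let $\mu=\frac1M\sum_iA_i$. Then
$$\mathrm{Gap}_I:=\sum_iH(v_{I_i})-H(\bar v_I)=\frac1S\sum_{t,i}\Big(A_i\ln\frac{A_i}\mu-A_i+\mu\Big)\ge\frac1S\sum_{t,i:\,A_i(t)>8\mu(t)}A_i(t).$$
Call a drop in round $t$ *large* if it exceeds $8\sum_{t'=t}^{t+S-1}\mu(t')$. A large drop is counted $S$ times in the last sum, so the large drops total at most $\mathrm{Gap}_I$. The other drops contribute at most $\lceil\epsilon M\rceil\cdot8S\sum_t\mu(t)=O(L/S)$ to $\sum_t\mathrm{Top}_I(t)$. Over all expanded nodes this is $O(JR/S)$.

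It remains to sum the gaps. The differences $\sum_iH(v_{I_i})-H(v_I)$ telescope to $O(\lambda R)$. By (3),
$$\|v_I-\bar v_I\|\le\|\bar v_I\|-\|v_I\|+2L,$$
and the right side sums to at most $(T+1)R+2JR$. By (4), $\sum_I\mathrm{Gap}_I=O(\lambda R+\lambda JR/S)$. Since $J\ge S$, the lemma follows. ∎

**Proof of Theorem 5.** If $I$ is a leaf or $P_I$ lies in one edge, offers (a) give $v_I(t)=0$ for $t\ge1$. If $I$ is steep, (1) gives $v_I(t)\le\gamma(U(P_I)-L)+2L/M$. The stopping nodes are disjoint, so their norms total at most
$$R+(T+1)\big(\gamma(U(P)-R)+2R/M\big).$$

Now sum Lemma 10 over the expanded nodes, using (3) for the exceptions, and apply Lemma 11. Since $v_I(T)\le\|v_I\|/(T+1)$,
$$\sum_{\text{roots }I}v_I(T)\le\gamma(U(P)-R)+O(\lambda^2R/S)=\gamma(U(P)-R)+O(\kappa R).$$
The gains left out of $\sum_{\text{roots}}\hat w(I)$ total at most $\gamma(U(P)-R)+2R/M$. This proves the upper bound for $V$, and $W\le V+4\kappa U(P)$. Lemmas 6 and 8 and a median of independent runs complete the proof. ∎

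## 3 Analysis for Strings with One Peak

Let $y=uv$ have length $m$, with $u$ opening and $v$ closing. We work with $E=2D$.

A grid point $(i,j)$ means that the first $i$ letters of $u$ and the last $j$ letters of $v$ have been consumed. In a matching, the pairs between $u$ and $v$ separate the other letters into runs, and a run of $r$ letters costs $\lceil r/2\rceil$ at best. So $E(y)$ is the cost of a shortest grid path with the following steps:

* Step $(1,1)$ costs 0 if the two letters match, and 2 otherwise.
* Steps $(1,0)$, $(2,0)$, $(0,1)$ and $(0,2)$ cost 2.

The *piece* between grid points $a\le a'$ is the string consumed between them. Its $E$-value is at least $|\Delta(i-j)|$. Let $\Phi(a)$ be the $E$-value of the string remaining at $a$.

**Lemma 12.** *If $i'\le i$ or $j'\le j$, then $\Phi(i,j)\le\Phi(i',j')+|(i-j)-(i'-j')|+2$.*

The proof is in the appendix.

Set
$$\gamma=\lambda^{-9},\qquad B=\lceil n^{1/\lambda^{12}}\rceil,\qquad R=B/\gamma^2.$$
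The value $E(y)$ is within a factor two of a string edit distance. Taking $c=2^{\lambda^2}$ in [3] therefore gives a *seed*: a $K$-estimate of $E(y)$ in time $mn^{O(1/\lambda)}$, where $K=2^{O(\lambda^2)}$. Strings shorter than $c$ are solved exactly.

We define a procedure $\mathrm{Refine}(h,t)$ for strings of length at most $(B/2)^h$. For a suitable constant $C$, it will return an $\alpha_{h,t}$-estimate of $E$, where
$$\alpha_{h,t}=(1+C\gamma^2)^h\big(1+K(1-\gamma)^t\big).$$
We only use $h=O(\lambda^{12})$, so $\alpha_{h,t}=O(K)$.

**Algorithm $\mathrm{Refine}(h,t)$.**

1. Compute a seed $b\le2m$. If $t=0$, return it. If $b\le B^3$, which includes the case $h=0$, compute $E$ exactly by dynamic programming on the diagonals $|i-j|\le b$.

2. Put $\theta=\lfloor b/B^2\rfloor$. For $0<k<B$, *column $k$* consists of the grid points whose coordinates are multiples of $\theta$ and satisfy $|i+j-km/B|\le3\theta$ and $|i-j|\le2b$. Column 0 is the source $(0,0)$, and column $B$ is the sink $(|u|,|v|)$.

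3. Join $a\le a'$ in consecutive columns by a *forward edge*. Its cost $U_0$ is the result of $\mathrm{Refine}(h-1,t-1)$ on its piece, which has length at most $2m/B$. Whenever vertices satisfy $i'\le i$ or $j'\le j$, add a *back edge* $(i,j)\to(i',j')$ with $U_0=|\Delta(i-j)|+2$.

4. Let $F$ be the $U_0$-distance from the source. Put
$$\rho=F(\text{sink})/R,\qquad\tau=\lfloor F/\rho\rfloor,\qquad p=(i-j)/\rho,\qquad U=U_0/\rho+1.$$

5. A forward edge is *eligible* if $\Delta\tau-|\Delta p|\ge\gamma U+4$. Its *scale* is the power of two $c$ with $c\le U<2c$. Shrink both intervals of its piece inward to multiples of $\lceil\gamma^2c\rho/K\rceil$, emptying an interval that contains no multiple. Let $N$ be the result of $\mathrm{Refine}(h-1,t)$ on the shrunken piece, plus twice the number of removed letters. Equal shrunken pieces share one call.

6. The gain of an eligible edge is $U-N/\rho$, clipped to $[0,\gamma(U-|\Delta p|)]$. All other gains are 0. Apply Theorem 5, making the calls of step 5 only when a layer is read. Return $\min\{F(\text{sink}),\rho W\}$.

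By Lemmas 2 and 12, both $U_0$ and $\rho w$ are at least the decrease of $\Phi$ along any edge. So every source–sink path costs at least $E(y)$ in either measure. In particular $\rho\ge b/(KR)$, which implies $\gamma^2\rho/K\ge\theta\ge2$.

All offsets are $O(KR)$. So are all levels, since the sink has a back edge to every vertex. The required inequalities for $U$ and $g$ follow from steps 4–6, and (1) holds with $\gamma'=\gamma$. Every back edge satisfies
$$\Delta\tau\le U\le|\Delta p|+2.\tag{5}$$

**Lemma 13.** *The graph has the switching property. Reading a layer takes $B\cdot2^{O(\lambda^2)}$ calls.*

*Proof.* Let $Q,Q'$ straddle the same pair. Let $a$ be the end of $Q$ and $a'$ the start of $Q'$. Then $\tau(a)-\tau(a')\ge|p(a)-p(a')|+4$, so by (5) there is no back edge $a'\to a$.

Hence there is a back edge $a\to a'$. It costs at most $\tau(a)-\tau(a')\le U(Q)+U(Q')$. Following $Q$, then this edge, then $Q'$ proves switching.

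Next fix a layer $\ell$, a scale $c$, and a window of width $\gamma c/2$ for the offset of the tail. Consider the eligible edges that cross the layer and fit these choices. Their tails have levels in $(\ell-2c,\ell]$.

Suppose that two of them, $e$ and $e'$, start in columns $k$ and $k'\ge k+2$. There is a back edge from the tail of $e'$ to the head of $e$. By (5) and eligibility,
$$\tau(\mathrm{tail}\,e')\ge\tau(\mathrm{head}\,e)-|\Delta p(e)|-\gamma c/2-2\ge\tau(\mathrm{tail}\,e)+\gamma c/2.$$
So only $O(1/\gamma)$ columns occur. Given the column, both ends of the edge are determined to within $O(c\rho)$. This leaves $(K/\gamma)^{O(1)}$ shrunken pieces. There are $O(\log n)$ scales and $O(KR/\gamma)$ windows, which gives the bound. ∎

**Lemma 14.** *$\mathrm{Refine}(h,t)$ returns an $\alpha_{h,t}$-estimate of $E(y)$.*

*Proof.* Use induction on $h$. Step 1 is clear, and the lower bound follows from Theorem 5. Write $\alpha=\alpha_{h-1,t}$ and $\alpha^-=\alpha_{h-1,t-1}$, so that $(1-\gamma)\alpha^-+\gamma\le\alpha$.

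On an optimal grid path, take the first point with $i+j\ge km/B$ for each $0<k<B$, and round its coordinates down to multiples of $\theta$. This gives a path $P$ of $B$ forward edges with
$$\sum_{e\in P}E(e)\le E(y)+O(B\theta)\le(1+\gamma^2)E(y),$$
where $E(e)$ is the value of the piece of $e$. In particular, $\rho R=F(\text{sink})=O(\alpha E(y))$.

If $F(\text{sink})\le\alpha E(y)$, we are done. Otherwise
$$\rho U(P)\le\alpha^-(1+\gamma^2)E(y)+\rho B\le(1+O(\gamma))\rho R,$$
so $U(P)-R=O(\gamma R)$.

For $e\in P$, put $w^\circ=U-\gamma(U-|\Delta p|)$. Then
$$\rho w^\circ\le(1-\gamma)\alpha^-E(e)+\gamma E(e)+\rho\le\alpha E(e)+\rho.$$
If $e$ is eligible, then $w\le\max\{w^\circ,N/\rho\}$ and $N\le\alpha E(e)+O(\gamma^2\rho U)$. If it is not, then $w\le w^\circ+\gamma(U-\Delta\tau+\gamma U+4)$. Summing over $P$,
$$\rho w(P)\le\alpha(1+\gamma^2)E(y)+O(\gamma^2\rho R).$$
Theorem 5 adds another $O(\gamma^2\rho R)$, since $\kappa\le\gamma^2$. Thus $\rho W\le(1+C\gamma^2)\alpha E(y)$. ∎

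**Proof of Theorem 3.** Take the least $h$ with $(B/2)^h\ge n$, so $h=O(\lambda^{12})$. Take $t=\lceil\gamma^{-1}\ln(K/\gamma)\rceil=O(\lambda^{11})$. Then $\alpha_{h,t}=1+O(\sigma)$.

Each call makes $B^{O(1)}$ calls that decrease $t$ and $B^{1+O(\zeta)}$ calls that do not. Each call shortens the string by a factor $B/2$. The total length at depth $j\le h$ is therefore at most
$$m(2/B)^j\,2^jB^{O(t)}B^{(1+O(\zeta))j}=mn^{O(\zeta)}.$$
The other work in a call is $n^{O(1/\lambda)}$ per letter. ∎

## 4 Main Algorithm & Analysis

Set $k=\lceil n^{1/\lambda^2}\rceil$ and $B=\lceil n^{1/\lambda}\rceil$. Cancel adjacent pairs $a\bar a$ in $y$ until none remain, and let $m$ be the resulting length. If $m\le B^3$, use the cubic algorithm. Otherwise, assume that recursive calls on strings of length at most $2m/k$ return $\alpha$-estimates, where $\alpha\le2$. We will compute an $(\alpha+O(\sigma))$-estimate of $D(y)$.

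### 4.1 Sealing Deep Hills

Cut $y$ into $k$ nearly equal parts. Within each part, pair parentheses with a stack, ignoring their types. The substring from an opening letter to its stack partner is a *hill*. Hills are nested or disjoint. Each hill $J$ has $D(J)\ge1$, because no adjacent pair $a\bar a$ remains.

Letters outside all hills are *free*. In a part, the free closing letters precede the free opening letters. Cut between them. This gives at most $2k$ *blocks*, each with free letters of only one direction. A pair of a matching is *long* if it joins different blocks.

**Lemma 15.** *In any matching:*

1. *The number of zero-cost pairs leaving a hill is at most the number of faulty letters in it.*
2. *The number of hills containing an end of a long pair is at most the total number of faulty letters.*

*Proof.* (1) Take the prefix of the hill that ends at the last zero-cost pair leaving to the left. Its non-faulty opening letters are matched within it, and its height is nonnegative. So it has at least as many faulty opening letters as zero-cost pairs leaving left. Symmetrically, the pairs leaving right are charged to faulty closing letters.

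(2) Consider the segment that follows a left end of a long pair, up to the next such left end or the end of the block. By non-crossing, no pair leaves this segment. So the height falls to a new minimum in the segment at most as often as there are faulty closing letters in it.

Now suppose a hill contains left ends of long pairs, and let $i$ be the last one. Either the hill's closing letter is $i$, which is then faulty, or it gives a new minimum in the segment after $i$. Thus these hills number at most the faulty closing letters. Right ends are charged symmetrically to faulty opening letters. ∎

A hill becomes balanced if we delete its faulty letters and its ends of leaving pairs. By part 1, any disjoint hills satisfy $\sum D(J)\le4D(y)$. The same argument gives $D(J')\le4D(J)$ for nested hills $J'\subseteq J$.

We first compute a 64-estimate $c_0(J)$ of every $D(J)$. Decompose the forest of hills into heavy paths, by length. On each path, and for each power of two $x\le4m$, use binary search with recursive calls to find consecutive hills, the outer with estimate above $x$ and the inner with estimate at most $x$. The ends of the path serve as sentinels.

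Hills on the inner side have $D\le4x$, and hills on the outer side have $D>x/8$. Let $c_0(J)=4x$ for the least $x$ that puts $J$ on the inner side. Each letter lies in the top hills of $O(\log n)$ heavy paths, so these calls have total length $O(m\log^3n)$.

Let $c(J)$ be the larger of $c_0(J)$ and the sum of $c$ over the children of $J$. Each $c(J)$ is a sum of $c_0$ over disjoint hills. So the sum $c_*$ of $c$ over maximal hills is at most $256D(y)$.

We try every guess $b=m/2^i\ge1$ with $i\ge0$ and $c_*\le256b$. Every guess will produce an upper bound on $D(y)$. The *correct* guess has $D(y)\le b<2D(y)$.

Call a hill $J$ *open* if $\sum_{J'\supsetneq J}1/c(J')<1/\sigma$. The maximal hills that are not open are *sealed*.

**Lemma 16.** *There are $O(b/\sigma)$ open hills. Some matching of cost at most $(1+8\sigma)D(y)$ has no end of a long pair in a sealed hill.*

*Proof.* Represent each hill $J$ by a real interval of length $c(J)$, nested as the hills are. Spread mass 1 uniformly over the interval of each open hill. The total density is at most $1/\sigma+1$, on a set of length $c_*$. This proves the first claim.

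Take an optimal matching, and let $\mathcal J$ be the set of sealed hills containing an end of a long pair. By Lemma 15, these hills have at most $2D(y)$ ancestors in total. Hence
$$\frac1\sigma\sum_{J\in\mathcal J}c(J)\le\sum_{J'}\frac1{c(J')}\sum_{J\in\mathcal J,\,J\subsetneq J'}c(J)\le2D(y).$$

Process the hills $J\in\mathcal J$ one at a time. Suppose that $r$ pairs currently leave $J$. By Lemma 15(1), the pairs touching $J$ and the unmatched letters of $J$ together cost at least $r/2$. Remove these pairs and match $J$ optimally within itself.

Any remaining pair that encloses one of the $r$ freed partners encloses $J$, and hence all the partners. So we may match the partners among themselves. Do this separately for those before, inside and after the block of $J$. By Lemma 2(3), the cost is at most $r/2+3$.

No letter becomes an end of a long pair unless it was one already. The total cost rises by at most $D(J)+3\le4c(J)$. Summing over $\mathcal J$ proves the second claim. ∎

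### 4.2 Decomposition into Ladders

A *token* is a sealed hill, or a letter outside the sealed hills. Give each token a *size* $X$ and a *weight* $\omega\le X$:

| Token | $X$ | $\omega$ |
|---|---|---|
| Free letter | $1$ | $b/m$ |
| End letter of an open hill | $1$ | $1$ |
| Sealed hill $J$ | $c(J)+\lvert J\rvert b/m$ | $c(J)+\lvert J\rvert b/m$ |

The total weight is $O(b/\sigma)$. A *run* is a sequence of consecutive tokens in one block. Every run $z$ satisfies
$$|z|\le\omega(z)m/b,\qquad D(z)\le X(z)\le|\mathrm{height}(z)|+2\omega(z)\le2D(z)+2\omega(z).\tag{6}$$

We locate the gaps between tokens by cumulative size. To *round at resolution $r$*, move the gap at $x$ to the first gap at or after $r\lfloor x/r\rfloor$, keeping the ends of the block or run fixed. Rounding preserves order and moves each gap by less than $r$. A range of size $x$ contains $O(1+x/r)$ rounded gaps.

For each power of two $x$, call the recursion on all runs of size at most $3x$ whose ends are rounded at resolution $\sigma^2x$. These calls have total length $O(m\sigma^{-4}\log n)$. By rounding and Lemma 2(2), they give for every run $z$ a value $\tilde D(z)$ with
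$$D(z)\le\tilde D(z)\le\alpha D(z)+O(\sigma^2X(z)).\tag{7}$$

Let the run $u$ precede the run $v$. A *ladder* consumes $u$ from the left and $v$ from the right, by two kinds of move. A *jump* consumes a run $z$ from one side, at cost $D(z)$. A *rung* consumes one letter token from each side, at the $D$-value of those two letters.

Let $\mathrm{lad}(u,v)$ be the least cost of a ladder. By Lemma 2(2), $D(uv)\le\mathrm{lad}(u,v)$. Moving an end of $u$ or $v$ by size $r$ changes $\mathrm{lad}$ by at most $r$. To extend a ladder, add a jump. To shorten it, remove the tokens from their moves.

A *decomposition* cuts $y$ into runs and groups them into non-crossing pairs $(u,v)$, where $v$ may be empty. Every decomposition satisfies $D(y)\le\sum D(uv)$.

**Lemma 17.** *One can compute a set $\Pi$ of $k^{O(1)}$ gaps such that, for the correct guess, some decomposition with cuts in $\Pi$ has $\sum\mathrm{lad}(u,v)\le(1+O(\sigma))D(y)$.*

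*Proof.* Take the matching of Lemma 16. The long pairs between two given blocks form a nested *bundle*. Its ends span runs $u$ and $v$ that contain no ends of other long pairs. On these runs the matching costs at least $\mathrm{lad}(u,v)$.

The rest of $y$ consists of runs matched within themselves. We get a decomposition of the required cost with $O(k^2)$ cuts. It remains to locate the cuts.

The height of a gap is the height of the prefix before it. Let $N(i)$ count the zero-cost pairs over gap $i$. It is within $O(b)$ of the height of $i$. The number $N(i,i')$ of zero-cost pairs over both $i$ and $i'$ is the minimum of $N$ on $[i,i']$. Every block attains its minimum height at an end. So for block boundaries $i,i'$, the value $N(i,i')$ is within $O(b)$ of the height of some block boundary.

Consider a bundle between blocks $[i,i']$ and $[j,j']$. The pairs over its two inner cuts are those in the bundle or enclosing it, so there $N=N(i',j)$. The pairs over its two outer cuts enclose the bundle, and start before $i$ or end after $j'$. These pairs are nested, so there $N=\max\{N(i,j),N(i',j')\}$.

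Thus each cut has height within $O(b)$ of the height of a block boundary. By (6), all gaps with this property lie in $O(k^2)$ ranges of size $O(b/\sigma)$. Let $\Pi$ consist of their roundings at resolution $\sigma b/k^2$. Rounding the cuts changes the total cost by $O(\sigma b)$. ∎

### 4.3 Estimating One Ladder

Fix runs $u,v$. The free opening letters of $u$ and the free closing letters of $v$ are *plain*. Raise the weight of the other free letters to 1, so that $\omega=X$ on every token that is not plain. Let $\Omega$ be the resulting weight of $u$ and $v$.

By Lemma 2(4), $\Omega$ is at most a constant times the sum of $D(uv)$ and the old weight. So $\sum\Omega=O(b/\sigma)$ over the decomposition of Lemma 17. We discard pairs whose $\Omega$ exceeds this bound.

**Lemma 18.** *For each remaining pair, one can compute a number between $D(uv)$ and*
$$(\alpha+O(\sigma))\,\mathrm{lad}(u,v)+O(\sigma^2\Omega).$$
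*This takes time $mn^{O(\zeta)}$, plus recursive calls of length $O(m/(\sigma B))$ each and total length $mB^{O(\zeta)}$.*

*Proof.* A *piece* $z$ is a subrun of $u$ followed by a subrun of $v$. Its plain letters form a one-peak string. Apply Theorem 3 to that string and add $\omega(z)$. By Lemma 2(2), the result satisfies
$$D(z)\le\mathrm{crude}(z)\le(1+O(\sigma))D(z)+3\omega(z).\tag{8}$$

We never return more than $\mathrm{crude}(uv)$. So for the upper bound we may assume $\Lambda:=\mathrm{lad}(u,v)\le\Omega/\sigma$. If $\Omega\le B^2$, the exact algorithm with threshold $B^2/\sigma$ then suffices. Otherwise put $\rho=\Omega/B$ and $\mu=9\rho$.

**Geometry.** A state $a=(a_1,a_2)$ records the sizes consumed from $u$ and $v$. Write $\mathrm{off}(a)=a_1-a_2$, and use the $\ell_1$ norm. Comparing sizes with heights, the piece $z$ between two states satisfies
$$|\Delta\mathrm{off}|\le2D(z)+2\omega(z).\tag{9}$$

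Let $\omega(a)$ be the weight consumed. Interpolate it linearly in each coordinate, with slope 1 beyond the ends. It is 1-Lipschitz and strictly increasing in each coordinate. So any two points on a curve $C_\ell=\{\omega=\ell\rho\}$ have distance $|\Delta\mathrm{off}|$.

**Vertices.** Round states at resolution $\sigma^2\rho\ge1$. Let $\mathcal N_\ell$ consist of the rounded states that have $|\mathrm{off}|=O(\Omega/\sigma)$ and lie within distance $O(\Omega/\sigma)$ of $C_\ell$, with sufficiently large constants. It has $B^{O(1)}$ elements.

Level 0 is a copy of $\mathcal N_0$. For $1\le\ell\le B$, levels $2\ell-1$ and $2\ell$ are copies of $\mathcal N_\ell$. Let $\delta(a)$ be the distance from a vertex to its own curve. The source is the initial state at level 0. The sink is the final state at level $R=2B$.

**Edges.** There are three kinds of edge $a\to a'$, each with a base cost $U_0$. For the first two we require $a\le a'$ and $\Delta\omega\le3\rho\Delta\tau$.

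* A *piece edge* goes from level $2\ell$ to level $2\ell+1$. Its base cost is the crude estimate of its piece.
* A *crossing edge* goes from level $2\ell-1$ to a level $2\ell'$ with $\ell'\ge\ell$, provided the segment $aa'$ passes within $\rho$ of each of $C_\ell,\dots,C_{\ell'}$. Its base cost is the sum of $\tilde D$ over the two consumed runs.
* A *side edge* goes to any vertex of the same or a lower level. Its base cost is $\|a-a'\|+\delta(a)+\delta(a')$.

Put $U=U_0/\mu+(\Delta\tau)^+$ and $p=\sigma^2\,\mathrm{off}/(2\mu)$. By (9) and the definition of side edges, $|\Delta p|\le\sigma^2U$ on every edge.

A piece edge is *eligible* if $\delta(a)$, $\delta(a')$ and $|\Delta\mathrm{off}|$ are all at most $\rho/\sigma^2$. Its gain is $(U_0-N)/\mu$ clipped to $[0,1]$, where $N$ is the recursive estimate for its piece. All other gains are 0.

Piece and crossing edges satisfy (1) with $\gamma=2\sigma^2$ and $\gamma'=2$, since its right side is then at least $2(1-\sigma^2)\Delta\tau$. We apply Theorem 5 and return $\min\{\mathrm{crude}(uv),\mu(W-R)\}$.

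**Switching.** By (6), a crossing edge has $\|a-a'\|=O(\mu U)$. Let $Q,Q'$ straddle a common pair whose level is $2\ell-1$ or $2\ell$. Let $x\in Q$ and $x'\in Q'$ have that level, and put $Z=U(Q)+U(Q')$.

Two piece edges cannot be consecutive, so each of $x,x'$ lies on a crossing or side edge of its path. Let $a$ be the first vertex of $Q$ at or after $x$, and let $a'$ be the last vertex of $Q'$ at or before $x'$. Both are within $O(\mu Z)$ of $C_\ell$ and of their own curves.

Straddling gives $|p(a)-p(a')|=O(Z)$. Hence $\|a-a'\|=O(\mu Z/\sigma^2)$. The side edge $a\to a'$ now gives $\mathrm{dist}(x,x')=O(Z/\sigma^2)\le\lambda^{20}Z$.

**Lower bound.** Along any edge, the $D$-value of the unconsumed string decreases by at most $U_0-\mu g$, by Lemma 2(2). Every source–sink path $Q$ has $\sum(\Delta\tau)^+\ge R$. Thus $\mu(w(Q)-R)\ge D(uv)$.

**Upper bound.** In an optimal ladder, mark each move that takes $\omega$ from below some $\ell\rho$ to at least $\ell\rho$. Make each marked move a crossing edge. Make the possibly empty stretch before each marked move a piece edge. After rounding, this is a source–sink path $P$. Its vertices belong to the sets $\mathcal N_\ell$ by (6), (9) and $\Lambda\le\Omega/\sigma$.

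Rounding, and paying for a marked rung as two jumps, cost $O(\sigma^2\rho)$ per edge. This is $O(\sigma^2\Omega)$ in all.

By (6) and (9), the lengths of the crossing edges and the values $|\Delta\mathrm{off}|$ of the piece edges sum to $O(\Lambda+\Omega)$. So the additive errors in (7) total $O(\sigma^2(\Lambda+\Omega))$.

An ineligible piece edge of $P$ has $|\Delta\mathrm{off}|>\rho/\sigma^2$, or adjoins a crossing edge of length at least $\rho/(2\sigma^2)$. There are therefore $O(\sigma^2(\Lambda+\Omega)/\rho)$ of them, and each has additive error at most $9\rho$ in (8).

On an eligible edge with piece $z$,
$$U_0-\mu g\le\max\{N,U_0-9\rho\}\le(\alpha+O(\sigma))D(z).$$
Altogether, $\mu(w(P)-R)\le(\alpha+O(\sigma))\Lambda+O(\sigma^2\Omega)$. Since $\mu U(P)=O(\Lambda+\Omega)$, Theorem 5 adds only $O(\sigma^2(\Lambda+\Omega))$.

**Cost.** Building the graph takes $B^{O(1)}$ uses of Theorem 3 and $mB^{O(1)}$ other work. In one layer, the tail of an eligible edge lies in one of $O(B/\sigma)$ squares of side $O(\rho/\sigma^2)$. The tail determines the head to within $O(\rho/\sigma^2)$.

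So a layer has $B\sigma^{-O(1)}$ eligible edges. By (6), each of their pieces has length at most $3\rho m/b=O(m/(\sigma B))$. Only $B^{O(\zeta)}$ layers are read. ∎

### 4.4 Approximation Factor and Running Time

**Proof of Theorem 4.** For each guess $b$, apply Lemma 18 to all remaining pairs of runs with ends in $\Pi$. Find the decomposition of least estimated cost by the usual interval dynamic program on $\Pi$. Return the minimum over all guesses.

The result is at least $D(y)$. For the correct guess, Lemmas 17 and 18 bound it by
$$(\alpha+O(\sigma))D(y)+O(\sigma^2\cdot b/\sigma)=(\alpha+O(\sigma))D(y).$$
The recursion has depth $O(\lambda^2)$, so the final factor is $1+O(\lambda^{-4})$. This also justifies the assumption $\alpha\le2$.

Apart from recursion, a call takes time $mn^{O(\zeta)}$. Its recursive calls are of two kinds:

* Those for $c_0$ and $\tilde D$ have length at most $2m/k$ and total length $m\log^{O(1)}n$.
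* Those of Lemma 18 have length $O(m/(\sigma B))$ and total length $mk^{O(1)}B^{O(\zeta)}=mB^{O(\zeta)}$.

For a large enough constant $C$, their lengths $m_i$ therefore satisfy $\sum m_i^{1+C\zeta}\le m^{1+C\zeta}$. The total length at each depth is at most $m^{1+C\zeta}$, and the time bound follows. ∎

**Proof of Theorem 1.** Cancel adjacent pairs, recording them as pairs of cost 0. If at most $B^3$ letters remain, find an optimal matching.

Otherwise, construct $\Pi$ for every guess, using Theorem 4 for the estimates that this requires. Use Theorem 4 again to estimate $D(uv)$ for all pairs of runs with ends in $\Pi$. Choose the decomposition of least estimated cost. By Lemma 17, it satisfies
$$\sum D(uv)\le(1+O(\lambda^{-4}))D(y).$$

Find a matching for each chosen string $uv$ recursively. Their union is a matching of $y$. The chosen strings are disjoint and have length $O(m/k)$, so there are $O(\lambda^2)$ depths, each of total length at most $n$. The time is $n^{1+O(\zeta)}$, and the factor is $1+O(\lambda^{-2})\le1+1/\lambda$. ∎

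## 5 Conclusion

Strings can be repaired to $\mathrm{Dyck}(s)$ almost optimally in almost-linear time. The same holds for transcripts of a stack, which form the same language. We make no claim for the other memory checking languages of [17].

The result is asymptotic, and its parameters take effect only for extremely large $n$. It remains open whether a constant factor is possible in time $n\log^{O(1)}n$, or deterministically in time $n^{1+o(1)}$.

## References

1. A. Abboud, A. Backurs, V. Vassilevska Williams. If the current clique algorithms are optimal, so is Valiant's parser. FOCS 2015.
2. A. Aho, T. Peterson. A minimum distance error-correcting parser for context-free languages. SIAM J. Comput., 1972.
3. A. Andoni, R. Krauthgamer, K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010. arXiv:1005.4033.
4. A. Andoni, N. Nosatzki. Edit distance in near-linear time: it's a constant factor. FOCS 2020.
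5. A. Backurs, K. Onak. Fast algorithms for parsing sequences of parentheses with few errors. PODS 2016.
6. M. Charikar, O. Geri, M. Kim, W. Kuszmaul. On estimating edit distance: alignment, dimension reduction, and embeddings. ICALP 2018.
7. S. Chi, R. Duan, T. Xie, T. Zhang. Faster min-plus product for monotone instances. STOC 2022.
8. D. Das, J. Gilbert, M. Hajiaghayi, T. Kociumaka, B. Saha. Dynamic Dyck and tree edit distance: decompositions and reductions to string edit distance. FOCS 2025. arXiv:2510.17799.
9. D. Das, T. Kociumaka, B. Saha. Improved approximation algorithms for Dyck edit distance and RNA folding. ICALP 2022. arXiv:2112.05866.
10. F. di Gravina. Deterministic combinatorial $k$-Dyck edit distance in $O(n)+\tilde O(k^3)$ time. arXiv:2612.06163.
11. D. Fried, S. Golan, T. Kociumaka, T. Kopelowitz, E. Porat, T. Starikovskaya. An improved algorithm for the $k$-Dyck edit distance problem. SODA 2022.
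12. M. Koucký, M. Saks. Simple, deterministic, fast (but weak) approximations to edit distance and Dyck edit distance. SODA 2023.
13. X. Mao, A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702.
14. P. Massart. The tight constant in the Dvoretzky–Kiefer–Wolfowitz inequality. Ann. Probab., 1990.
15. OpenAI. An almost-linear approximation scheme for edit distance. Preprint, September 2026, github.com/openai/math.
16. A. Rakhlin, K. Sridharan. Online learning with predictable sequences. COLT 2013.
17. B. Saha. Efficiently computing edit distance to Dyck language. arXiv:1311.2557.
18. M. Saks, C. Seshadhri. Estimating the longest increasing sequence in polylogarithmic time. FOCS 2010.
19. J. Steinhardt, P. Liang. Adaptivity and optimism: an improved exponentiated gradient algorithm. ICML 2014.
20. E. Ukkonen. Algorithms for approximate string matching. Information and Control, 1985.

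## Appendix

**Proof of Lemma 2.** (1) Inserting $a\bar a$ cannot increase $D$. For the converse, remove the two letters from an optimal matching. If they are paired together, or if one of them is unmatched, the cost does not rise.

Otherwise their two partners are freed. If both old pairs cost 1, leave the partners unmatched. If one old pair costs 0, assume by symmetry that it joins $a$ to a closing letter on its right. The pair containing $\bar a$ is nested inside it and costs 1. The two partners can then be paired without a crossing, at cost at most 1.

(2) Make $z$ balanced with $D(z)$ edits, which changes $D(uzv)$ by at most $D(z)$. Then cancel it using (1).

(3) Among any three consecutive letters, some two adjacent ones may be paired at cost at most 1. Pair and remove such letters until at most two remain, and leave those unmatched.

(4) Deleting the at most $2D(y)$ faulty letters of an optimal matching leaves a balanced string. ∎

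**Proof of Lemma 12.** By Lemma 2(2), changing one coordinate by $r$ changes $\Phi$ by at most $2\lceil r/2\rceil\le r+1$. This proves the claim unless both $i'<i$ and $j'<j$. In that case it suffices to show in addition that $\Phi(i+1,j+1)\le\Phi(i,j)$.

Remove the first and last letters from an optimal matching of the string remaining at $(i,j)$. If they are paired together, or if one of them is unmatched, the cost does not rise.

Otherwise the partner of the first letter precedes the partner of the last. In a one-peak string no closing letter precedes an opening letter, so the two old pairs cannot both cost 0. For the same reason, the two partners may be paired at cost at most 1. This creates no crossing. ∎
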